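\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\vf{\varphi}
\def\a{\alpha}
\def\b{\beta}
\def\d{\delta}
\def\l{\lambda}
\def\s{\sigma}
\def\z{\zeta}
\def\k{\kappa}
\def\D{\Delta}
\def\G{\Gamma}
\def\Om{\Omega}
\def\pp{\partial}
\def\C{\mathbb C}
\def\BB{\mathcal B}
\def\HH{\mathcal H}
\def\LL{\mathcal L}
\def\UU{\mathcal U}
\def\VV{\mathcal V}
\def\EE{\mathcal E}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Uniform local limit theorem]{Asymptotic expansion and uniform local limit theorem on hyperbolic coverings}
\author{Claude}
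\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p(t,x,y)$ be the heat kernel of a regular covering of a closed Riemannian manifold with non-elementary hyperbolic deck group, and let $\l_0$ be the bottom of the spectrum. Without any curvature assumption, we prove the complete expansion
$$p(t,x,y)\sim t^{-3/2}e^{-\l_0t}\big(C_0(x,y)+C_1(x,y)t^{-1}+C_2(x,y)t^{-2}+\cdots\big),$$
with remainders of optimal order in $t$ and $d(x,y)$. On the universal cover of a negatively curved manifold, we give an asymptotic formula with relative error $O(1/t)$ uniformly in all $x$ and $y$.

The main step is to show that the Green function is holomorphic in $\sqrt{\l_0-\l}$. It follows that the spectrum is purely absolutely continuous near $\l_0$. The proof solves a renormalized resolvent equation in a scale of Banach spaces, and it also applies to symmetric random walks on hyperbolic groups.
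\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $m$. Let $X\to M$ be a connected regular Riemannian covering whose deck group $\G$ is word hyperbolic and non-elementary. We write $d$ for the distance on $X$ and $dz$ for its volume. By the \emph{negatively curved case} we mean that $M$ has negative sectional curvature and $X$ is its universal cover.

Let $\D=-\Div\nabla$, let $p(t,x,y)$ be the kernel of $e^{-t\D}$, and let $\l_0$ be the infimum of the spectrum of $\D$ on $L^2(X)$. One has $t^{-1}\log p(t,x,y)\to-\l_0$, and $\l_0>0$ by a theorem of Brooks \cite{Br}. In the negatively curved case, Ledrappier and Lim \cite{LL} proved that for fixed $x$ and $y$,
\begin{equation}\label{LLT}
\lim_{t\to\infty}t^{3/2}e^{\l_0t}p(t,x,y)=C_0(x,y)>0.
\end{equation}
Their proof ends with a Tauberian argument and gives no rate. We remove the curvature assumption, find all the further terms, and let $x$ and $y$ move with $t$. The statements use the Green function and a truncation of it which is finite on the diagonal:
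\[
G_\l(x,y):=\int_0^\infty e^{\l t}p(t,x,y)\,dt,\qquad K_\l(x,y):=\int_1^\infty e^{\l t}p(t,x,y)\,dt\qquad(\Re\l\le\l_0).
\]

\begin{theo}[Asymptotic expansion]\label{expansion}
There are continuous functions $C_0,C_1,\dots$ on $X\times X$, with $C_0(x,y)\asymp(1+d(x,y))K_{\l_0}(x,y)$, and constants $A_N$ such that for all $N\ge1$, $t\ge1$ and $x,y\in X$,
\begin{equation}\label{eq:expansion}
\Big|t^{3/2}e^{\l_0t}p(t,x,y)-\sum_{j=0}^{N-1}\frac{C_j(x,y)}{t^j}\Big|\le A_N\,C_0(x,y)\Big(\frac{(1+d(x,y))^2}{t}\Big)^N.
\end{equation}
Moreover, $(\D_y-\l_0)C_0=0$ and $(\D_y-\l_0)C_{j+1}=(j+\frac32)C_j$.
\end{theo}

By the recursion, no $C_j(x,\cdot)$ vanishes on an open set. Thus the power of $t$ in \eqref{eq:expansion} is optimal for every $X$. On $\mathbb H^3$ one has $p=(4\pi t)^{-3/2}\frac{d}{\sinh d}e^{-t-d^2/4t}$, so the power of $d$ cannot be lowered either.

The expansion is informative when $d(x,y)$ is small compared with $\sqrt t$. Larger distances are described by a saddle point formula of the kind introduced by Daniels \cite{Da}. For $t>1$, we will see that $\l\mapsto e^{-\l t}K_\l(x,y)$ attains its minimum on $(-\infty,\l_0]$ at a single point $\l(t,x,y)<\l_0$.

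\begin{theo}[Uniform Local Limit Theorem]\label{uniform}
In the negatively curved case, there is $t_0$ such that, uniformly in $t\ge t_0$ and in all $x,y\in X$,
\begin{equation}\label{eq:saddle}
p(t,x,y)=\frac{e^{-\l t}K_\l(x,y)}{\sqrt{2\pi\,\pp_\l^2\log K_\l(x,y)}}\Big(1+O\Big(\frac1t\Big)\Big)\qquad\text{at }\l=\l(t,x,y),
\end{equation}
and
\begin{equation}\label{eq:twosided}
p(t,x,y)\asymp\frac{1+d(x,y)}{t^{3/2}}\,\min_{\l\le\l_0}e^{-\l t}K_\l(x,y).
\end{equation}
For general $X$ and any $\Lambda>0$, the same holds in the region $d(x,y)\le\Lambda t$, with $t_0$ and the constants depending on $\Lambda$.
\end{theo}

We do not know whether the restriction $d(x,y)\le\Lambda t$ can be dropped for general $X$. The theorem determines the exact range of validity of \eqref{LLT}.

\begin{cor}\label{gaussian}
Set $\ell:=2\sqrt\pi\,C_0/K_{\l_0}\asymp1+d$. For $t\ge t_0$ and $d=d(x,y)\le\Lambda t$,
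\[
p(t,x,y)=\frac{C_0(x,y)}{t^{3/2}}\exp\Big(-\l_0t-\frac{\ell(x,y)^2}{4t}+O\Big(\frac{1+d}t+\frac{d^3}{t^2}\Big)\Big).
\]
Along any sequence $(t,x,y)$ with $t\to\infty$, the ratio $t^{3/2}e^{\l_0t}p(t,x,y)/C_0(x,y)$ tends to $1$ if and only if $d(x,y)=o(\sqrt t)$.
\end{cor}

On symmetric spaces, results of this kind come from spherical analysis: see Bougerol \cite{Bo} for the local limit theorem, and Davies--Mandouvalos \cite{DM} and Anker--Ji \cite{AJ} for estimates uniform in space. For finite range random walks on free groups, the Green function is algebraic \cite{La1} and complete expansions are known; see Chevalier \cite{Ch}. For symmetric walks, the leading term was obtained by Gou\"ezel and Lalley \cite{GL} on cocompact Fuchsian groups and by Gou\"ezel \cite{G} on all non-elementary hyperbolic groups. Their strategy is the one followed in \cite{LL}, and by Hong \cite{H} for metric trees. To our knowledge, nothing beyond the leading term was known for hyperbolic groups and coverings outside the symmetric-space and tree-like cases.

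The results above are deduced from the following description of the Green function.

\begin{theo}[Square root singularity]\label{sqrt}
For every $s_1>0$ there are a convex neighborhood $W$ of $[0,s_1]$ in $\C$ and $C>0$ such that, for all $x,y\in X$, the function
\[
\vf(s)=\vf_{x,y}(s):=\log K_{\l_0-s^2}(x,y),\qquad0\le s\le s_1,
\]
extends holomorphically to $W$ and satisfies
\[
|\vf|\le C(1+d(x,y))\ \text{ on }W,\qquad-\vf'\ge C^{-1}(1+d(x,y))\ \text{ on }[0,s_1].
\]
\end{theo}

For $x\ne y$ the difference $G_\l-K_\l$ is entire in $\l$, so $G_\l(x,y)$ is also holomorphic in $\sqrt{\l_0-\l}$.

\begin{cor}\label{ac}
For some $\e>0$, the spectrum of $\D$ on $L^2(X)$ contains $[\l_0,\l_0+\e]$ and is purely absolutely continuous there.
\end{cor}

The problem of continuing the square root behavior off the real axis was raised by Lalley for surface groups \cite{La2}. Our method solves it for all non-elementary hyperbolic groups.

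\begin{theo}\label{walks}
Let $\mu$ be a symmetric probability measure on $\G$ whose support is finite and generates $\G$, and let $1/R$ be its spectral radius. Then $\sum_nr^n\mu^{*n}(g)$ is a holomorphic function of $\sqrt{R-r}$ near $r=R$, and the Markov operator has purely absolutely continuous spectrum near $1/R$. If $\mu$ is aperiodic, there is a complete asymptotic expansion $\mu^{*n}(g)\sim R^{-n}n^{-3/2}\sum_{j\ge0}c_j(g)n^{-j}$ with $c_0(g)>0$.
\end{theo}

Recent results on the spectral type of such operators give logarithmic regularity \cite{Bd} or absence of eigenvalues \cite{N} for certain groups and tilings. They concern the whole spectrum, while ours concern only its edge.

As in \cite{La2,GL,G,LL}, we start from the resolvent equation $\pp_\l G_\l=G_\l*G_\l$. Those papers extract from it an approximate scalar differential equation. We treat it as an exact differential equation for the two-point function $u=\log K_\l$. The right side blows up at $\l_0$, but it becomes holomorphic in $u$ after multiplication by a scalar $\k(u)$ coming from a transfer operator. The resulting vector field loses one factor $1+d(x,y)$ in the decay of cross ratios. This is the loss allowed in the abstract Cauchy--Kovalevskaya theorem of Ovsyannikov, Nirenberg and Nishida \cite{Ni}, whose method we borrow. The solution is holomorphic in a new time $\tau$, and $\l_0-\l$ vanishes to order two in $\tau$. No mixing estimate for the geodesic flow is needed.

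Section~\ref{sec:2} collects preliminaries. Section~\ref{sec:3} proves the Ancona--Gou\"ezel inequality without curvature assumption, using a Hardy inequality in place of the random barriers of \cite{G,LL}. In Section~\ref{sec:4} we construct $\k$, and in Section~\ref{sec:5} we prove Theorem~\ref{sqrt}. Section~\ref{sec:6} derives the results on the heat kernel. Appendix I contains the estimate for $\l\to-\infty$, which is the only place where negative curvature is used. Appendix II treats random walks.

\begin{remark}
The letters $c,C$ denote positive constants which may change at each occurrence and never depend on $t$ or on points of $X$. We write $f\asymp g$ for $cg\le f\le Cg$. In Sections~\ref{sec:2}--\ref{sec:5} we fix an arbitrary interval $J=[\l_1,\l_0]$, and estimates are uniform in $\l\in J$.
\end{remark}

\section{Hyperbolic geometry and potential theory}\label{sec:2}

\subsection{Hyperbolic geometry}\label{sec:geometry}
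Fix $o\in X$ and write $|z|=d(o,z)$, $|g|=|go|$ and $R_0=\operatorname{diam}M$. Every point is within $R_0$ of $\G o$. Since $X$ is quasi-isometric to $\G$, there is $\d$ such that the Gromov product $(x|y)_w=\frac12(d(w,x)+d(w,y)-d(x,y))$ satisfies
\begin{equation}\label{hyp}
(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\d.
\end{equation}
All geodesics below are minimizing. Given a unit speed geodesic $(x_t)$ from $x=x_0$ to $y$, set $\pr(w):=(w|y)_x$. This function is $1$-Lipschitz and $\pr(x_t)=t$. The triangle inequality and \eqref{hyp} give
\begin{equation}\label{proj}
0\le d(w,x_t)-(x|y)_w-|t-\pr(w)|\le2\d,
\end{equation}
and therefore
\begin{equation}\label{proj2}
0\le(x|w)_{x_t}-(t-\pr(w))_+\le\d,\qquad0\le(y|w)_{x_t}-(\pr(w)-t)_+\le\d.
\end{equation}
The next lemma is a variant of \cite[Lemma 2.4]{G}.

\begin{lem}\label{extension}
There are a finite set $F\subset\G$ and $D_0$ such that for all $x,y,z\in X$, some $a\in F$ satisfies $(x|az)_o\le D_0$ and $(y|az)_o\le D_0$.
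\end{lem}
\begin{proof}
Take four elements of infinite order with eight distinct fixed points at infinity. There is $D$ such that their $n$-th powers $a_1,\dots,a_4$ satisfy $(a_io|a_jo)_o\le D$ and $(a_i^{-1}o|a_j^{-1}o)_o\le D$ for $i\ne j$ and all $n\ge1$. Fix $n$ so that $|a_i|>2D+3\d$. By \eqref{hyp}, each of $(x|a_io)_o$, $(y|a_io)_o$ and $(z|a_i^{-1}o)_o$ exceeds $D+\d$ for at most one $i$. Let $a$ be an $a_i$ for which none does. Then $(ao|az)_o=|a|-(a^{-1}o|z)_o>D+2\d$, and \eqref{hyp} gives the lemma with $D_0=D+2\d$.
\end{proof}

For $b\in X$, let $\varrho_b$ be the distance defined by the length element $e^{-\b_0d(b,\cdot)}ds$. By \cite[Lemma 4.10]{BHK}, we can fix $\b_0\in(0,1)$ so small that
\begin{equation}\label{floyd}
\varrho_b(z,z')\asymp e^{-\b_0(z|z')_b}\min\{1,d(z,z')\}.
\end{equation}

\begin{lem}\label{cutoff}
Let $D\ge0$ and $D'=D+\d+1$. For all $b,x\in X$ there is a continuous $\chi_{b,x}:X\to[0,1]$ with $\chi_{b,x}(z)=1$ if $(x|z)_b\le D$, $\chi_{b,x}(z)=0$ if $(x|z)_b\ge D'$, and
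$|\chi_{b,x}(z)-\chi_{b,x}(z')|\le C(D)e^{-\b_0(z|z')_b}$.
\end{lem}
\begin{proof}
Let $Z=\{z:(x|z)_b\le D\}$. If $z\in Z$ and $(x|z')_b\ge D'$, then $(z|z')_b\le D+\d$ and $d(z,z')\ge1$, so $\varrho_b(z,z')\ge c$. Take $\chi_{b,x}=(1-\varrho_b(\cdot,Z)/c)_+$.
\end{proof}

\subsection{Potential theory}
The manifold $X$ has bounded geometry. We use the local elliptic Harnack inequality and the following standard bounds (see \cite{LY}):
\begin{gather}
p(t,x,y)\le Ct^{-m/2}e^{-cd(x,y)^2/t}\ \ (t\text{ bounded}),\qquad p(t,x,y)\ge e^{-C(t+d(x,y)^2/t)}\ \ (t\ge1),\label{gauss}\\
p(t,x,y)\le Cp(t+t',x',y')\quad\text{if }t\ge1,\ 1\le t'\le2,\ d(x,x'),d(y,y')\le R_0+1.\label{parabolic}
\end{gather}
A function $f$ is called $\l$-harmonic if $\D f=\l f$.

\begin{lem}\label{finite}
The integral defining $K_{\l_0}(x,y)$ converges uniformly in $x,y$. It is bounded, and it tends to $0$ as $d(x,y)\to\infty$.
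\end{lem}
\begin{proof}
Fix $x',y'$ with $0<d(x',y')\le1$. If $G_{\l_0}(x',y')=\infty$, then there is a positive $\l_0$-harmonic function $\phi$, unique up to scalars \cite[Theorems 2.1 and 2.7]{Su}. The field $\nabla\log\phi$ then descends to $M$. Integrating $-\Div\nabla\log\phi=\l_0+|\nabla\log\phi|^2$ over $M$ contradicts $\l_0>0$. So $G_{\l_0}(x',y')<\infty$. For $t\ge1$ we have $p(t,x,y)\le\sup_zp(t,z,z)\le Cp(t+1,x',y')$. The lemma follows from \eqref{gauss} by dominated convergence.
\end{proof}

By \eqref{gauss}, $K_\l(x,y)\ge ce^{-Cd(x,y)}$, and
\begin{equation}\label{GK}
|G_\l(x,y)-K_\l(x,y)|\le Ce^{-cd(x,y)^2}\qquad\text{whenever }d(x,y)\ge1,\ \Re\l\le\l_0.
\end{equation}
Hence $\log G_\l=\log K_\l+O(e^{-d})$ for $d\ge1$ and $\l\in J$. With the Harnack inequality for $G_\l$, we obtain for all $x,x',y$
\begin{equation}\label{harnack}
K_\l(x,x)\asymp1,\qquad K_\l(x',y)\le Ce^{Cd(x,x')}K_\l(x,y).
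\end{equation}

For an open set $\Om$, let $G^\Om_\l$ be the Dirichlet Green function. We use two standard consequences of the strong Markov property and the Harnack inequality.
\begin{itemize}
\item[(B1)] If $x,z\in\Om$ and $G_\l(\cdot,z)\le aG_\l(\cdot,y)$ on $X\setminus\Om$, then $G_\l(x,z)\le G_\l^\Om(x,z)+aG_\l(x,y)$.
\item[(B2)] If $f\ge0$ is $\l$-superharmonic on $\Om$ and $\l$-harmonic on $B(b,2)\subset\Om$, then $f\ge cf(b)G^\Om_\l(\cdot,b)$ on $\Om\setminus B(b,1)$.
\end{itemize}
Apply (B2) to $f=G_\l(\cdot,z)$, or use \eqref{harnack} when two of the points are close. This gives
\begin{equation}\label{easy}
K_\l(x,y)K_\l(y,z)\le CK_\l(x,z)\qquad\text{for all }x,y,z.
\end{equation}
Write $(K*K)(x,y)=\int K(x,z)K(z,y)\,dz$. The semigroup property gives $K_\l*K_\l=\int_2^\infty(t-2)e^{\l t}p\,dt$. Thus for $\l<\l_0$,
\begin{equation}\label{riccati}
K_\l*K_\l\le\pp_\l K_\l=K_\l*K_\l+2K_\l-E_\l<\infty,\qquad E_\l:=\int_1^2(2-t)e^{\l t}p(t,\cdot,\cdot)\,dt.
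\end{equation}

\begin{lem}\label{spheres}
For all $k\ge0$, $\ \int_{k\le|z|\le k+1}K_{\l_0}(o,z)^2\,dz\le C$.
\end{lem}
\begin{proof}
We follow \cite[Lemma 2.5]{G}. By \eqref{harnack}, it suffices to bound $h_k=\sum_{k\le|g|<k+1}K_\l(o,go)^2$ uniformly in $k\in\mathbb N$ and $\l<\l_0$. By \eqref{riccati} this sequence is summable, so we may choose $k$ with $h_k$ maximal. For $g,g'$ in the $k$-th annulus, choose $a\in F$ with $(g^{-1}o|ag'o)_o\le D_0$. Then $|gag'|=2k+O(1)$, and $go$ is at bounded distance from a geodesic joining $o$ to $gag'o$. So the map $(g,g')\mapsto gag'$ has fibers of bounded size. By \eqref{easy}, $K_\l(o,go)K_\l(o,g'o)\le CK_\l(o,gag'o)$. Summing the squares gives $h_k^2\le Ch_k$.
\end{proof}

\section{Ancona--Gou\"ezel inequality without curvature}\label{sec:3}

For a function $u$ on $X\times X$, set
\[
\square u(x,x';y,y'):=u(x,y)-u(x',y)-u(x,y')+u(x',y').
\]

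\begin{theo}\label{ancona}
There is $\a_0>0$ such that, uniformly in $\l\in J$:
\begin{enumerate}
\item $K_\l(x,z)\le C(D)K_\l(x,y)K_\l(y,z)$ whenever $(x|z)_y\le D$;
\item $K_\l(x,y)\le Ce^{-cd(x,y)}$;
\item $|\square\log K_\l(x,x';y,y')|\le Ce^{-\a_0d(x,y)}$ whenever $d(x,x'),d(y,y')\le1$.
\end{enumerate}
\end{theo}

For fixed $\l<\l_0$, such inequalities go back to Ancona \cite{A}. The uniform version is due to Gou\"ezel \cite{G} for random walks and to \cite{LL} in the negatively curved case. By continuity, we may assume $\l<\l_0$ in the proof.

\subsection{Paths avoiding a ball}
Set $\EE_\l(f)=\int(|\nabla f|^2-\l f^2)$.

\begin{lem}[Hardy inequality]\label{hardy}
For $b\in X$ and $f\in H^1(X)$, $\ \int e^{-\b_0d(b,\cdot)}f^2\le C\EE_\l(f)$.
\end{lem}
\begin{proof}
Hyperbolic groups have the rapid decay property \cite{J,dH}: there is $q$ such that convolution by any function $\phi$ supported in $\{|g|\le n\}$, $n\ge1$, has norm at most $Cn^q\|\phi\|_2$ on $\ell^2(\G)$.

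Let $B=B(b,n)$. Cut $X$ into translates of a bounded fundamental domain. By \eqref{harnack}, the operator with kernel $K_\l$ on $L^2(B)$ has norm at most $C$ times that of convolution by $\phi(g)=K_{\l_0}(o,go)1_{|g|\le2n+C}$. Lemma~\ref{spheres} gives $\|\phi\|_2^2\le Cn$. The operator $G_\l-K_\l$ has norm at most $e^{\l_0}$. Hence
\[
\|1_B(\D-\l)^{-1/2}\|^2=\|1_BG_\l1_B\|\le Cn^{q+1},
\]
that is, $\int_Bf^2\le Cn^{q+1}\EE_\l(f)$. Multiply by $e^{-\b_0n}$ and sum over $n$.
\end{proof}

\begin{prop}\label{avoid}
Let $r$ be large and $\Om=X\setminus\overline B(b,r)$. If $(x|z)_b\le2\d$ and $d(b,x),d(b,z)\ge2r$, then
\[
G^\Om_\l(x,z)\le C\exp\big(d(b,x)-ce^{\b_0r/2}\big).
\]
\end{prop}
\begin{proof}
We use Agmon's method \cite{Ag}. Let $f=G^\Om_\l1_{B(z,1)}\in H^1_0(\Om)$ and $\psi=\eta e^{\b_0r/2}\varrho_b(\cdot,B(z,1))$, where $\eta>0$. The function $\psi$ is bounded and Lipschitz, and $|\nabla\psi|^2\le\eta^2e^{-\b_0d(b,\cdot)}$ on $\Om$. Testing $(\D-\l)f=1_{B(z,1)}$ against $e^{2\psi}f$ gives
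\[
\EE_\l(e^\psi f)=\int|\nabla\psi|^2e^{2\psi}f^2+\int_{B(z,1)}f\le\eta^2\int e^{-\b_0d(b,\cdot)}e^{2\psi}f^2+C.
\]
For a small fixed $\eta$, Lemma~\ref{hardy} now yields $\int e^{-\b_0d(b,\cdot)}e^{2\psi}f^2\le C$. On $B(x,1)$ we have $\psi\ge ce^{\b_0r/2}$ by \eqref{floyd}, and $f\ge cG^\Om_\l(x,z)$ by the Harnack inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{ancona}}
(1) We use an induction on scales, as in \cite{GL}. For $a,a'\ge10$, let $Q(a,a')$ be the supremum of
\[
\frac{G_\l(x,z)}{G_\l(x,y)G_\l(y,z)}
\]
over $\l$, over geodesics $(y_t)_{-a\le t\le a'}$ with $y_0=y$, and over $x\in\overline B(y_{-a},a/10)$, $z\in\overline B(y_{a'},a'/10)$. The function $Q$ is symmetric and bounded on bounded sets.

Let $a\ge a'$ with $a\ge a_0$, where $a_0$ is large. Set $b=y_{-a/2}$ and $\Om=X\setminus\overline B(b,a/20)$. We have $(y_{-a}|y_{a'})_b=0$, while $(x|y_{-a})_b$ and $(z|y_{a'})_b$ are at least $2a/5$. So $(x|z)_b\le2\d$ by \eqref{hyp}. Since $G_\l(x,z)\ge e^{-Ca}$, Proposition~\ref{avoid} gives $G^\Om_\l(x,z)\le a^{-1}G_\l(x,z)$. On $X\setminus\Om$ we have $G_\l(\cdot,z)\le Q(a/2,a')G_\l(y,z)G_\l(\cdot,y)$. By (B1),
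\[
Q(a,a')\le(1-a^{-1})^{-1}Q(a/2,a').
\]
Halve the larger argument until both are below $a_0$. The product of the factors is at most $\prod_{j\ge0}(1-2^{-j}/a_0)^{-2}$, so $Q$ is bounded. Together with \eqref{proj} and \eqref{harnack}, this proves (1).

(2) This follows from (1) and Lemma~\ref{finite}, by cutting a geodesic into pieces of a large fixed length.

(3) We contract oscillations, in the spirit of \cite{AS}. We may assume that $d=d(x,y)$ is large and replace $K_\l$ by $G_\l$. Let $(x_t)$ be a geodesic from $x$ to $y$, and set $\Om_t=\{\pr<t\}$ and $v=G_\l(\cdot,y')/G_\l(\cdot,y)$. Then $v\asymp1$ on $\Om_{d-3}$, and $x,x'\in\Om_2$. So it suffices to find $L\ge2$ such that
\begin{equation}\label{osc}
\osc_{\Om_{t-1}}v\le(1-c)\osc_{\Om_{t+L}}v\qquad(2\le t\le d-3-L).
\end{equation}
Put $b=x_t$, $\Om=\Om_{t+L}$ and $h=G_\l(\cdot,y)/G_\l(b,y)$. By \eqref{proj2} and (1), there is a constant $A$, independent of $L$, with $h\le AG_\l(\cdot,b)$ on $\Om_{t-1}$. For $w\notin\Om$, let $b'=x_{\pr(w)}$. Then $d(b,b')\ge L$, and $(w|b)_{b'}\le\d$ by \eqref{proj}. By (1), (2) and \eqref{easy},
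\[
K_\l(w,b)K_\l(b,y)\le CK_\l(w,b')K_\l(b',b)^2K_\l(b',y)\le Ce^{-cL}K_\l(w,y).
\]
For large $L$ we therefore have $G_\l(\cdot,b)\le h/2A$ outside $\Om$. Now (B1) gives $G^\Om_\l(\cdot,b)\ge h/2A$ on $\Om_{t-1}$. Apply (B2) to $(v-\inf_\Om v)h$ and to $(\sup_\Om v-v)h$. On $\Om_{t-1}$ we get
\[
v-\inf_\Om v\ge c\big(v(b)-\inf_\Om v\big),\qquad\sup_\Om v-v\ge c\big(\sup_\Om v-v(b)\big).
\]
These two inequalities imply \eqref{osc}.\qed

\begin{cor}\label{lower}
For $\l<\l_0$, $\ (K_\l*K_\l)(x,y)\ge c(1+d(x,y))K_\l(x,y)\,(K_\l*K_\l)(o,o)$.
\end{cor}
\begin{proof}
For integers $t\in[0,d(x,y)]$, the sets $Z_t=\{|\pr-t|\le D_0+R_0\}$ have bounded overlap. By \eqref{easy} and Theorem~\ref{ancona}(1), $K_\l(x,z)K_\l(z,y)\ge cK_\l(x,y)K_\l(x_t,z)^2$. It remains to show that $\int_{Z_t}K_\l(x_t,z)^2dz\ge c\int_XK_\l(o,z)^2dz$. After a translation, $|x_t|\le R_0$. Then $X=\bigcup_{a\in F}a^{-1}Z_t$ by Lemma~\ref{extension} and \eqref{proj2}, and we conclude by \eqref{harnack}.
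\end{proof}

\section{Transfer operator and renormalized integrals}\label{sec:4}

\subsection{Spaces of functions}
Fix $\b>0$ with $\b\le\b_0$ and $3\b\le\a_0$. For $\b\le\a\le3\b$, let $\BB_\a$ be the space of symmetric $\G$-invariant Borel functions $u:X\times X\to\C$ with
\[
\|u\|_\a:=\sup_{d(x,y)\le1}|u(x,y)|+\sup_{d(x,x'),d(y,y')\le1}e^{\a d(x,y)}|\square u(x,x';y,y')|<\infty.
\]
For $b\in X$, $Z\subset X$ and $f:X\to\C$, set
\[
[f]_{b,Z}:=\sup_Z|f|+\sup_{z,z'\in Z}e^{\b(z|z')_b}|f(z)-f(z')|,\qquad[f]_b:=[f]_{b,X}.
\]
These norms are submultiplicative, and $[f]_{b'}\le e^{\b d(b,b')}[f]_b$. If $\chi$ vanishes outside $Z$, then $[\chi f]_b\le[\chi]_b[f]_{b,Z}$. Let $\HH$ be the Banach algebra of Borel functions with $[f]:=[f]_o<\infty$.

\begin{lem}\label{chain}
If $u\in\BB_\a$ and $d(x,x')\le1$, then for all $y,z,z'$,
\begin{gather*}
|\square u(x,x';z,z')|\le C\|u\|_\a e^{-\a(z|z')_x},\\
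[u(x,\cdot)-u(x',\cdot)]_x\le C\|u\|_\b,\qquad|u(x,y)|\le C\|u\|_\b(1+d(x,y)).
\end{gather*}
\end{lem}
\begin{proof}
Cut a geodesic from $z$ to $z'$ into unit steps $z_j$. By \eqref{proj}, $d(x,z_j)\ge(z|z')_x+|j-j_0|$ for some real $j_0$. Summing $\square u(x,x';z_j,z_{j+1})$ gives the first bound. The choice $z'=x$ shows that $|u(x,z)-u(x',z)|\le C\|u\|_\b$, and the other two bounds follow.
\end{proof}

In particular $\BB_\a$ is a Banach space. For any fixed $x,x'$, the map $u\mapsto u(x,\cdot)-u(x',\cdot)$ is bounded and linear from $\BB_\b$ to $\HH$.

Set $u_\l:=\log K_\l$. By Theorem~\ref{ancona}, the family $(u_\l)_{\l\in J}$ is bounded in $\BB_{3\b}$. It is continuous in $\l$, uniformly on sets where $d(x,y)$ is bounded. Hence it is continuous in $\BB_{2\b}$.

\subsection{The renormalized integral}
Fix $\l_*\in(\l_1,\l_0]$ and write $u_*=u_{\l_*}$.

\begin{prop}\label{renorm}
There are an open ball $\UU\subset\BB_\b$ centered at $u_*$ and bounded holomorphic maps $\k:\UU\to\C$ and $\nu:\UU\to\HH^*$ with the following properties.
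\begin{enumerate}
\item If $e^{2u(o,\cdot)}$ is integrable, then $\nu_u(f)=\k(u)\int e^{2u(o,z)}f(z)\,dz$.
\item For $\l<\l_*$ close to $\l_*$, $\k(u_\l)$ is positive and $\k(u_\l)\,(K_\l*K_\l)(o,o)\asymp1$.
\end{enumerate}
\end{prop}

\begin{proof}
As in \cite{GL,G}, the integral is expressed through a transfer operator. We build it from a partition of unity instead of an automaton, which makes its leading eigenvalue simple.

\emph{Step 1. The operator.}
Set $D_1=D_0+\max_{a\in F}|a|$ and use Lemma~\ref{cutoff} with $D=D_1+2R_0$. Let $N=2D'+2R_0+1$ and $S=\{g\in\G:N\le|g|\le5N\}$. For $g\in S$, define
\[
\omega_g:=\frac{\chi_{go,o}}{\max\{1,\sum_{g'\in S}\chi_{g'o,o}\}},\qquad\omega_0:=1-\sum_{g\in S}\omega_g.
\]
These are non-negative elements of $\HH$, and $\omega_0=1$ on $B(o,1)$. If $|z|\ge2N$, some $g\in S$ has $go$ within $R_0$ of a geodesic from $o$ to $z$, so $\omega_0(z)=0$. Define
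\[
\LL_uf(z):=\sum_{g\in S}\omega_g(gz)\,e^{2u(g^{-1}o,z)-2u(o,z)}f(gz),\qquad m_u(f):=\int\omega_0\,e^{2u(o,\cdot)}f.
\]
By Lemma~\ref{chain}, the operator $\LL_u$ on $\HH$ and the form $m_u\in\HH^*$ are holomorphic in $u\in\BB_\b$. When $e^{2u(o,\cdot)}$ is integrable, the changes of variable $z\mapsto gz$ give
\begin{equation}\label{renewal}
\int e^{2u(o,\cdot)}(f-\LL_uf)=m_u(f).
\end{equation}
If $\omega_g(gz)>0$, then $(o|gz)_{go}\le D'$, so
\begin{equation}\label{outward}
|gz|\ge|z|+1.
\end{equation}
Write $\LL=\LL_{u_*}$, $b_n=\sup\LL^n1$ and $\rho=\lim b_n^{1/n}$.

\emph{Step 2. Irreducibility.}
We claim that for $k$ large and $z,w\in X$ with $|w|\ge k$, there are $g\in\G$ and $1\le n\le Ck$ such that
\begin{equation}\label{reach}
(gz|w)_o\ge k-C,\qquad\LL^nf(z)\ge c^nf(gz)\quad\text{for all }f\ge0.
\end{equation}
Choose $g'o$ within $R_0$ of the point at distance $k$ from $o$ on a geodesic to $w$. Choose $a\in F$ with $(g'^{-1}o|az)_o\le D_0$, and put $g=g'a$. Then $(gz|g'o)_o\ge|g'|-D_0$ and $(g'o|w)_o\ge k-R_0$, which gives the first inequality. We also have $(o|gz)_{go}\le D_1$.

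Cut a geodesic from $o$ to $go$ into $n$ pieces of length between $2N$ and $4N$, at points $y_0,\dots,y_n$. The numbers $(y_{i-1}|gz)_{y_i}$ are non-negative and add up to $(o|gz)_{go}$, so each is at most $D_1$. Choose $h_i\in\G$ with $d(h_io,y_i)\le R_0$, $h_0=1$ and $h_n=g$. Then $g_i=h_{i-1}^{-1}h_i$ belongs to $S$, and $(h_{i-1}o|gz)_{h_io}\le D$. Hence $\omega_{g_i}(g_i\cdots g_nz)\ge1/\#S$, which proves \eqref{reach}. The case $i=n$ shows that $\LL1\ge c$, so $\rho>0$.

\emph{Step 3. Quasi-compactness.}
We can write $\LL^nf(z)$ as a finite sum of terms $w(z)f(gz)$, with $0\le w\in\HH$. If $w(z)$ and $w(z')$ are both positive, then $(gz|gz')_o\ge(z|z')_o+n$ by \eqref{outward}. Moreover
\[
|w(z)f(gz)-w(z')f(gz')|\le\min\{w(z),w(z')\}|f(gz)-f(gz')|+|w(z)-w(z')|\sup|f|.
\]
Therefore
\begin{equation}\label{LY}
[\LL^nf]\le b_ne^{-\b n}[f]+C(n)\sup|f|.
\end{equation}
Let $[f]_\infty=\limsup_{|z|\to\infty}|f(z)|$. By Lemma~\ref{extension}, for each $z$ there are arbitrarily distant points $z'$ with $(z|z')_o\ge|z|-C$. So $|f(z)|\le[f]_\infty+Ce^{-\b|z|}[f]$, and by \eqref{outward},
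\begin{equation}\label{LY2}
\sup|\LL^nf|\le b_n\big([f]_\infty+Ce^{-\b n}[f]\big).
\end{equation}
Iterate \eqref{LY}, using \eqref{LY2} and $b_{in}\le b_n^i$. This gives
\[
[\LL^{jn}f]\le C(n)\,j\,(b_ne^{-\b n})^j[f]+C(n,j)[f]_\infty.
\]
The unit ball of $\HH$ is totally bounded for the seminorm $[\cdot]_\infty$, since $\{|z|\ge k\}$ is a finite union of sets on which $(z|z')_o\ge k-1$. Its image under $\LL^{jn}$ is thus covered by finitely many balls of radius $3C(n)j(b_ne^{-\b n})^j$. By Nussbaum's formula \cite{Nu}, the essential spectral radius is the exponential rate of such covering radii (compare \cite{He}). Letting $j\to\infty$ and then $n\to\infty$, we see that it is at most $\rho e^{-\b}$.

The spectral radius of $\LL$ is at least $\rho$, and every eigenvalue has modulus at most $\rho$. Hence there is an eigenvalue of modulus $\rho$.

\emph{Step 4. The eigenvalue $\rho$ is simple.}
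For $|\z|>\rho$ we have, pointwise, $|(\z-\LL)^{-1}f|\le\sup|f|\cdot(|\z|-\LL)^{-1}1$. Taking for $f$ an eigenfunction as in Step 3, we see that $(\z-\LL)^{-1}1$ has a pole at $\rho$. Its leading coefficient $h\ne0$ satisfies $h\ge0$ and $\LL h=\rho h$.

Any such $h$ has a positive infimum. Indeed, $[h]_\infty>0$ by \eqref{LY2}. Take $k$ large and $|w|\ge k$ with $h(w)\ge[h]_\infty/2$. For any $z$, the element $g$ in \eqref{reach} satisfies $h(gz)\ge[h]_\infty/4$, so $h(z)=\rho^{-n}\LL^nh(z)$ is bounded below.

If $f$ is a real eigenfunction for $\rho$, then $f-h\inf(f/h)$ is a non-negative eigenfunction with infimum $0$, so it vanishes. There is no Jordan block, because $\inf h>0$ implies $b_n\le C\rho^n$.

For $\e>0$ and $\l<\l_*$ close to $\l_*$, we have $\LL_{u_\l}h\ge(\rho-\e)h$. Since $m_{u_\l}(h)>0$, \eqref{renewal} gives $\rho-\e<1$. So $\rho\le1$.

\emph{Step 5. Perturbation.}
For $u$ near $u_*$, the isolated simple eigenvalue $\rho$ continues to an eigenvalue $\rho(u)$ of $\LL_u$ with projection $\Pi_u$, both holomorphic in $u$ \cite{Ka}. It is real when $u$ is real. The rest of the spectrum of $\LL$ does not contain $1$. Set
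\[
\k(u):=1-\rho(u),\qquad T_u:=\Pi_u+\k(u)\big(1-\LL_u(1-\Pi_u)\big)^{-1}(1-\Pi_u),\qquad\nu_u:=m_u\circ T_u.
\]
These maps are holomorphic and bounded on a small ball $\UU$, and $(1-\LL_u)T_u=\k(u)$. Applying \eqref{renewal} to $T_uf$ proves (1). As $\l\uparrow\l_*$,
\[
\k(u_\l)\int K_\l(o,\cdot)^2h=\nu_{u_\l}(h)\longrightarrow m_{u_*}(h)>0.
\]
Since $h\asymp1$, this proves (2).
\end{proof}

For $u\in\UU$ and a function $\Phi$ with $e^{-2u(o,\cdot)}\Phi\in\HH$, define
\[
I_u(\Phi):=\nu_u\big(e^{-2u(o,\cdot)}\Phi\big).
\]

\begin{cor}\label{invariance}
There is a non-empty open set $\UU_0\subset\UU$ on which $I_u(\Phi)=\k(u)\int\Phi$. For all $u\in\UU$, $g\in\G$ and $b\in X$,
\[
I_u(\Phi\circ g)=I_u(\Phi),\qquad|I_u(\Phi)|\le C\,[e^{-2u(b,\cdot)}\Phi]_b.
\]
\end{cor}
\begin{proof}
By Theorem~\ref{ancona}(2) and Lemmas~\ref{spheres} and~\ref{chain}, $e^{2u(o,\cdot)}$ is integrable for $u$ in a neighborhood $\UU_0$ of $(1+\eta)u_*$, where $\eta>0$ is small. The invariance means that
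\[
\nu_u\big(e^{2u(g^{-1}o,\cdot)-2u(o,\cdot)}f\circ g\big)=\nu_u(f)\qquad(f\in\HH).
\]
Both sides are holomorphic in $u$ and agree on $\UU_0$, hence on $\UU$. By invariance, it suffices to prove the last bound for $|b|\le R_0$, where it follows from Lemma~\ref{chain}.
\end{proof}

\section{Continuation of the Green function at $\l_0$}\label{sec:5}

\subsection{The renormalized resolvent equation}
For $u\in\UU$ and $\l\in\C$, set
\begin{align*}
\Phi_{x,y}(z)&:=e^{u(x,z)+u(z,y)-u(x,y)},\\
\VV(u,\l)(x,y)&:=I_u(\Phi_{x,y})+\k(u)\big(2-E_\l(x,y)e^{-u(x,y)}\big).
\end{align*}
This is holomorphic in $(u,\l)$, and symmetric and $\G$-invariant in $(x,y)$. It is Borel in $(x,y)$ for $u\in\UU_0$. It is then Borel for all $u\in\UU$, since continuation by power series involves only pointwise limits. For $\l<\l_*$ close to $\l_*$, equation \eqref{riccati} reads
\begin{equation}\label{realODE}
\k(u_\l)\,\pp_\l u_\l=\VV(u_\l,\l).
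\end{equation}
The essential point in the next estimate is that the exponent $\a$ is preserved.

\begin{prop}\label{tame}
Let $\b\le\a\le2\b$ and $u\in\UU$, with $\|u-u_*\|_\a\le1$ and $|\l-\l_*|\le1$. If $d(x,x'),d(y,y')\le1$ and $d=d(x,y)$, then
\[
|\VV(u,\l)(x,y)|\le C(1+d),\qquad|\square\VV(u,\l)(x,x';y,y')|\le C(1+d)e^{-\a d},
\]
with $C$ independent of $\a$.
\end{prop}
\begin{proof}
By \eqref{gauss}, $|E_\l e^{-u}|\le Ce^{-cd^2}$, and $\square$ kills constants. So we only have to treat $I_u(\Phi_{x,y})$.

Let $(x_t)$ be a geodesic from $x$ to $y$. For integers $t\in[0,d]$, put $\psi_t=\chi_{x_t,x}\,\chi_{x_t,y}$, using Lemma~\ref{cutoff} with $D=1+\d$. By \eqref{proj2}, $\psi_t=1$ where $|\pr-t|\le1$, and $\psi_t=0$ outside $Z_t:=\{|\pr-t|\le D'\}$. The functions $\vartheta_t=\psi_t\prod_{j<t}(1-\psi_j)$ add up to $1$. Only the indices $j\ge t-2D'$ matter in the product, so $[\vartheta_t]_{x_t}\le C$.

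Fix $t$, and write $b=x_t$, $Z=Z_t$ and $\square\Phi=\Phi_{x,y}-\Phi_{x',y}-\Phi_{x,y'}+\Phi_{x',y'}$. By Corollary~\ref{invariance}, applied to $\vartheta_t\Phi_{x,y}$ and $\vartheta_t\square\Phi$, it suffices to prove
\begin{equation}\label{piece}
[e^{-2u(b,\cdot)}\Phi_{x,y}]_{b,Z}\le C,\qquad[\square\Phi/\Phi_{x,y}]_{b,Z}\le Ce^{-\a d}.
\end{equation}
For $z,z'\in Z$ and $t'\in[0,d]$, \eqref{proj} gives $(z|z')_{x_{t'}}\ge(z|z')_b+|t-t'|-C$. Since $b\in Z$, Lemma~\ref{chain} yields
\begin{equation}\label{far}
[v-v(b)]_{b,Z}\le Ce^{-\a|t-t'|}\qquad\text{for }v=u(w,\cdot)-u(x_{t'},\cdot),\quad d(w,x_{t'})\le1.
\end{equation}

Write $e^{-2u(b,\cdot)}\Phi_{x,y}=e^q$, with $q=u(x,\cdot)+u(y,\cdot)-2u(b,\cdot)-u(x,y)$. Summing \eqref{far} along the geodesic gives $[q-q(b)]_{b,Z}\le C$. Also $q(b)=-\square u(x,b;y,b)-u(b,b)$. Cutting both halves of the geodesic into unit steps, we get $|\square u(x,b;y,b)|\le C\sum_{i,j\ge0}e^{-\a(i+j)}$. This proves the first bound in \eqref{piece}.

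For the second, put
\[
A(z)=\square u(x,x';y,z),\qquad B(z)=\square u(x,z;y,y'),\qquad\gamma=\square u(x,x';y,y').
\]
Then $\Phi_{x',y}=\Phi_{x,y}e^A$, $\Phi_{x,y'}=\Phi_{x,y}e^B$ and $\Phi_{x',y'}=\Phi_{x,y}e^{A+B-\gamma}$. Hence
\[
\square\Phi/\Phi_{x,y}=(1-e^A)(1-e^B)+e^{A+B}(e^{-\gamma}-1).
\]
Lemma~\ref{chain} gives $|A(b)|\le Ce^{-\a t}$, so $[A]_{b,Z}\le Ce^{-\a t}$ by \eqref{far} with $t'=0$. In the same way $[B]_{b,Z}\le Ce^{-\a(d-t)}$. Finally $|\gamma|\le Ce^{-\a d}$. The second bound follows by submultiplicativity.
\end{proof}

We now solve the system
\begin{equation}\label{ODE}
u(\tau)=u_*+\int_0^\tau\VV(u(\tau'),\l(\tau'))\,d\tau',\qquad\l(\tau)=\l_*+\int_0^\tau\k(u(\tau'))\,d\tau'.
\end{equation}
The integrals are taken along the segment $[0,\tau]$, for each $(x,y)$ separately. Fix $\e\le1/2$ such that $2\e$ is smaller than the radius of $\UU$.

\begin{prop}\label{CK}
For small $T>0$, \eqref{ODE} has a holomorphic solution $\{|\tau|<T\}\to\UU\times\C$. It coincides with any continuous solution on an interval $(-T',0]$, $T'\le T$, which stays within $\e$ of $(u_*,\l_*)$ in $\BB_{2\b}\times\C$.
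\end{prop}
\begin{proof}
Set $\a(\tau)=2\b-\b|\tau|/T$. Consider pairs $(u,\l)$ such that $\l(\tau)$ and each $u(\tau)(x,y)$ are holomorphic for $|\tau|<T$, with the distance
\[
\sup_\tau\max\big\{\|u(\tau)-\tilde u(\tau)\|_{\a(\tau)},\,|\l(\tau)-\tilde\l(\tau)|\big\}.
\]
The closed ball of radius $\e$ around the constant pair $(u_*,\l_*)$ is complete. By Cauchy's estimates, its elements are holomorphic as maps into $\BB_\b\times\C$.

The bounds of Proposition~\ref{tame} hold on the ball of radius $2\e$ in $\BB_\a\times\C$. By Cauchy's estimates again, the same bounds hold, up to a constant factor, for the Lipschitz constants of $\VV(\cdot)(x,y)$ and $\square\VV(\cdot)(x,x';y,y')$ on the ball of radius $\e$. The function $\k$ is also bounded and Lipschitz there. Moreover, for all $d\ge0$,
\[
\int_0^{|\tau|}(1+d)e^{-\a(r)d}\,dr\le(T+T/\b)\,e^{-\a(\tau)d}.
\]
For small $T$, the right side of \eqref{ODE} therefore maps our ball to itself and is a $\frac12$-contraction. This gives the solution. The same estimate on $(-T',0]$ shows that the distance between two solutions is at most half of itself.
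\end{proof}

\subsection{Proof of Theorem~\ref{sqrt}}
Choose $\l_1<\l_0-s_1^2$, and let $\l_*\in(\l_1,\l_0]$. By Proposition~\ref{renorm}(2) and \eqref{riccati}, $0<1/\k(u_\l)\le C\pp_\l K_\l(o,o)$ for $\l<\l_*$ close to $\l_*$. Since $K_{\l_*}(o,o)<\infty$, the new time
\[
\tau(\l):=-\int_\l^{\l_*}\frac{d\l'}{\k(u_{\l'})}
\]
is finite. By \eqref{realODE}, the curve $(u_\l,\l)$ parametrized by $\tau$ solves \eqref{ODE}. By Proposition~\ref{CK}, it extends holomorphically to a disc $|\tau|<T$. On this disc, $|u(\tau)(x,y)|\le C(1+d(x,y))$ by Lemma~\ref{chain}. Corollary~\ref{lower}, \eqref{riccati} and Proposition~\ref{renorm}(2) give, for small $\tau\le0$,
\begin{equation}\label{speed}
\pp_\tau u(\tau)(x,y)\ge c(1+d(x,y)).
\end{equation}

If $\l_*<\l_0$, then $\l'(0)=\k(u_*)>0$ by Proposition~\ref{renorm}(2). So $s=\sqrt{\l_0-\l(\tau)}$ is a holomorphic coordinate near $\tau=0$, and $s'(0)<0$.

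Let now $\l_*=\l_0$. The function $K_\l(o,o)$ is the Laplace transform of a positive function, with abscissa of convergence $\l_0$. By Landau's theorem it has no holomorphic extension to a neighborhood of $\l_0$. Hence $\l'(0)=0$. On the other hand, \eqref{speed} and Lemma~\ref{spheres} give, for small $\tau<0$,
\[
\frac1{\l'(\tau)}\le C\int K_{\l(\tau)}(o,z)^2dz\le C\int K_{\l_0}(o,z)^2e^{-c|\tau||z|}dz\le\frac C{|\tau|}.
\]
Thus $\l''(0)<0$. So $\l_0-\l(\tau)=s(\tau)^2$, where $s$ is again a holomorphic coordinate with $s'(0)<0$.

In both cases, $\vf(s)=u(\tau(s))(x,y)$ is holomorphic and $O(1+d(x,y))$ on a disc centered at $\sqrt{\l_0-\l_*}$ which does not depend on $x,y$. By \eqref{speed} and Cauchy's estimates, $-\vf'\ge c(1+d(x,y))$ at the real points of a smaller disc. Finitely many such discs cover $[0,s_1]$. The extensions agree, because $\log K_{\l_0-s^2}(x,y)$ is real analytic for $s>0$.\qed

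\section{Proofs of Theorems~\ref{expansion} and~\ref{uniform}}\label{sec:6}

Throughout this section, $d=d(x,y)$, $n=1+d$ and $\vf=\vf_{x,y}$. After shrinking $W$, each derivative of $\vf$ is $O(n)$ on $W$. Fix $\e>0$ such that $W$ contains the disc $|s|\le2\e$.

\subsection{Spectral measure and asymptotic expansion}
Let $\mu_{x,y}$ be the spectral measure of $\D-\l_0$ for the vectors $e_x=e^{\l_0/2}p(\frac12,x,\cdot)$ and $e_y$. It is a real measure on $[0,\infty)$ of total variation at most $C$. For $t\ge1$ and $\z>0$,
\[
e^{\l_0t}p(t,x,y)=\int e^{-(t-1)E}d\mu_{x,y}(E),\qquad\int\frac{d\mu_{x,y}(E)}{E+\z}=e^\z K_{\l_0-\z}(x,y).
\]
By Theorem~\ref{sqrt}, the last integral equals $e^{\z+\vf(\sqrt\z)}$ on the disc $|\z|<4\e^2$ slit along the negative axis. This function is bounded and has continuous boundary values. By Stieltjes inversion, $\mu_{x,y}$ is absolutely continuous on $[0,\e^2]$, with density $-\frac1\pi e^{-E}\Im e^{\vf(i\sqrt E)}$. Setting $E=\xi^2$, we obtain, uniformly in $x,y$,
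\begin{align}
e^{\l_0t}p(t,x,y)&=-\frac2\pi\int_0^\e e^{-t\xi^2}\,\Im e^{\vf(i\xi)}\,\xi\,d\xi+O(e^{-\e^2t})\label{edge1}\\
&=\frac1{\pi i}\int_{-i\e}^{i\e}e^{ts^2+\vf(s)}s\,ds+O(e^{-\e^2t}).\label{edge2}
\end{align}

\begin{proof}[Proof of Corollary~\ref{ac}]
The vectors $e_x$ span a dense subspace of $L^2(X)$, because $e^{-\D/2}$ is injective. Their spectral measures are absolutely continuous on $[0,\e^2]$. Since $\vf'(0)\le-c$, their densities are comparable to $\sqrt E$ for small $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{expansion}]
Write $e^{\vf(s)}=\sum_ja_js^j$ and $K=K_{\l_0}(x,y)=a_0$. The coefficients are real, $a_j=O(n^jK)$, and $-a_1\asymp nK$. Define
\[
C_j(x,y):=(-1)^{j+1}\frac{1\cdot3\cdots(2j+1)}{2^{j+1}\sqrt\pi}\,a_{2j+1}.
\]
Then $C_0\asymp nK$ and $C_j=O(n^{2j}C_0)$.

Suppose first that $n\le\eta t$, where $\eta$ is small. Since $\vf'(0)$ is real, $|e^{\vf(i\xi)}|\le Ke^{Cn\xi^2}\le Ke^{t\xi^2/2}$. Taylor's formula gives
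\[
\Im e^{\vf(i\xi)}=\sum_{j<N}(-1)^ja_{2j+1}\xi^{2j+1}+O\big(K(n\xi)^{2N+1}e^{t\xi^2/2}\big).
\]
Insert this in \eqref{edge1}. The remainder contributes $O(Kn^{2N+1}t^{-N-3/2})$. The main terms, integrated over $[0,\infty)$, give $\sum_{j<N}C_jt^{-j-3/2}$. Their tails and the error in \eqref{edge1} are $O(Kn^{2N}e^{-\e^2t/2})$, because $K\ge e^{-Cn}\ge e^{-\e^2t/2}$. This proves \eqref{eq:expansion} in this range.

Suppose now that $n\ge\eta t$, so that $n^2/t\ge\eta n\ge\eta$. By \eqref{parabolic},
\begin{equation}\label{crude}
e^{\l t}p(t,x,y)\le CK_\l(x,y)\qquad(t\ge1,\ \l_0-1\le\l\le\l_0).
\end{equation}
Hence $t^{3/2}e^{\l_0t}p\le CC_0n^{1/2}\le CC_0n^2/t$. Each term on the left of \eqref{eq:expansion} is then bounded by a multiple of the right side.

The $C_j$ are continuous, by induction, since \eqref{eq:expansion} is locally uniform. For a test function $\psi$, the function $f(t)=\int e^{\l_0t}p(t,x,\cdot)\psi$ has derivative $-\int e^{\l_0t}p(t,x,\cdot)(\D-\l_0)\psi$. Both have complete expansions. Integrating that of $f'$ from $t$ to $\infty$ and comparing coefficients gives the equations for the $C_j$ in the sense of distributions. Elliptic regularity completes the proof.
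\end{proof}

\subsection{Green function at complex parameters}

\begin{lem}\label{damping}
There is $c>0$ such that for all $\l<\l_0$, $\xi\in\mathbb R$ and $d\ge6$, with $k=\max\{1,|\l|^{1/2}\}$,
\[
|G_{\l+ik\xi}(x,y)|\le(1+c\xi^2)^{-d/4k}\,G_\l(x,y).
\]
\end{lem}
\begin{proof}
Let $h=G_\l(\cdot,y)$ and $v=G_{\l+ik\xi}(\cdot,y)/h$, so that $|v|\le1$. Multiply distances by $k$. The rescaled metrics have uniformly bounded geometry, and $|\l|/k^2\le1$. In the rescaled metric,
\[
\mathcal Av=i\xi'v,\qquad\text{where }\mathcal A=-h^{-2}\Div(h^2\nabla\,\cdot\,),\quad\xi'=\xi/k.
\]
Let $B=B(w,r_0)$ be a ball of small fixed radius $r_0\le1$, at distance at least $1$ from $y$. On $B$ we have $h\asymp h(w)$, so $\mathcal A$ is uniformly elliptic in divergence form. Also $\mathcal A|v|^2=-2|\nabla v|^2$. The lower bound for the Dirichlet Green function of $\mathcal A$ on $B$, and the mean value inequality for subsolutions, give
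\[
\sup_B|v|^2-|v(w)|^2\ge c\int_{\frac12B}|\nabla v|^2,\qquad|v(w)|^2\le C\int_{\frac14B}|v|^2.
\]
Let $\psi$ be a cutoff supported in $\frac12B$ and equal to $1$ on $\frac14B$. Multiply the equation by $\psi^2h^2\bar v$, integrate, and take imaginary parts. By the Cauchy--Schwarz inequality,
\[
\xi'^2\int\psi^2|v|^2\le C\int_{\frac12B}|\nabla v|^2.
\]
Altogether, $(1+c\xi'^2)|v(w)|^2\le\sup_B|v|^2$. Starting from $x$, we can iterate this at least $kd-3\ge kd/2$ times. We conclude using $(1+c\xi^2/k^2)^{k^2}\ge1+c\xi^2$.
\end{proof}

\subsection{The saddle point}
We use Laplace's method in the following form. Let $\Psi$ be holomorphic near $[-i\e',i\e']$, with $\e'$ fixed, $\Psi(0)=\Psi'(0)=0$ and $\Psi''(0)\asymp t$. Suppose that $|\Psi'''|,|\Psi''''|\le B\le\Psi''(0)/\e'$ on this segment. Then
\begin{equation}\label{laplace}
\int_{-\e'}^{\e'}e^{\Psi(i\xi)}d\xi=\sqrt{\frac{2\pi}{\Psi''(0)}}\Big(1+O\Big(\frac1t\Big)\Big),\qquad\int_{-\e'}^{\e'}\xi e^{\Psi(i\xi)}d\xi=O(Bt^{-5/2}).
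\end{equation}
Indeed, $e^{\Psi(i\xi)}=e^{-\Psi''(0)\xi^2/2}\big(1-\frac i6\Psi'''(0)\xi^3\big)+O\big((B\xi^4+B^2\xi^6)e^{-ct\xi^2}\big)$, and odd terms integrate to zero.

\begin{proof}[Proof of Theorem~\ref{uniform}]
The function $U(\l)=\log K_\l(x,y)$ is strictly convex. Its derivative tends to $1$ at $-\infty$, and to $+\infty$ at $\l_0$ by Theorem~\ref{sqrt}. So for $t>1$ there is a unique $\l=\l_0-\s^2$, $\s>0$, with $U'(\l)=t$. This is $\l(t,x,y)$. We will prove \eqref{eq:saddle} together with $U''(\l)\asymp t^3/n^2$, and \eqref{eq:twosided} follows. We assume that $t$ is large.

By convexity, $t\s^2\le U(\l_0)-U(\l)\le C-U(\l)$. Integrating the lower bound \eqref{gauss} over $[t/4,t/2]$ gives $-U(\l)\le t\s^2/2+C(t+d^2/t)$. Hence
\begin{equation}\label{apriori}
\s\le C(1+d/t).
\end{equation}
In the region $d\le\Lambda t$ we therefore have $\s\le s_1$ for some $s_1=s_1(\Lambda)$, and only Cases 1 and 2 below occur. In the negatively curved case we fix a large $s_1$. When $\s\le s_1$,
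\begin{equation}\label{relations}
2\s t=-\vf'(\s)\asymp n,\qquad4\s^2U''(\l)=2t+\vf''(\s).
\end{equation}

\emph{Case 1: $\s\le\s_0$, where $\s_0$ is a small constant.}
Here $n\le C\s_0t$. Move the contour in \eqref{edge2} to the segment $[\s-i\e,\s+i\e]$. The horizontal sides contribute $O(e^{-\e^2t/2})$. Set
\[
\Psi(z)=t(\s+z)^2+\vf(\s+z)-t\s^2-\vf(\s).
\]
Then $\Psi'(0)=0$ and $\Psi''(0)=2t+O(n)\asymp t$. So \eqref{laplace} applies with $\e'=\e$ and $B=Cn\asymp\s t$. We get
\begin{align*}
e^{\l_0t}p(t,x,y)&=\frac{e^{t\s^2+\vf(\s)}}\pi\int_{-\e}^\e(\s+i\xi)e^{\Psi(i\xi)}d\xi+O(e^{-\e^2t/2})\\
&=e^{t\s^2+\vf(\s)}\,\frac\s\pi\sqrt{\frac{2\pi}{\Psi''(0)}}\Big(1+O\Big(\frac1t\Big)\Big).
\end{align*}
The exponential error is absorbed because the main term is at least $ct^{-3/2}e^{-Cn}$. Since $\Psi''(0)=4\s^2U''(\l)$, this is \eqref{eq:saddle}, and $U''(\l)\asymp t/\s^2\asymp t^3/n^2$.

\smallskip
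In the two remaining cases, set $k=\max\{1,|\l|^{1/2}\}$ and $\Psi(z)=U(\l+kz)-U(\l)-ktz$. We first show that on a fixed disc around $0$, $\Psi$ is holomorphic and
\begin{equation}\label{common}
d\asymp kt,\qquad|\Psi''|+|\Psi'''|+|\Psi''''|\le Ct,\qquad G_{\l+kz}=K_{\l+kz}\big(1+O(e^{-cd^2})\big).
\end{equation}

\emph{Case 2: $\s_0\le\s\le s_1$.}
Here $k\asymp1$, and $d\asymp t$ by \eqref{relations}. Moreover $U(\l+kz)=\vf(\sqrt{\s^2-kz})=O(t)$ for small $z$. Cauchy's estimates and \eqref{GK} give \eqref{common}.

\emph{Case 3: $\s\ge s_1$, in the negatively curved case.}
Here $\l=-k^2$, $k$ is large, and $k\le Cd/t$ by \eqref{apriori}. For $|z|<c_0\sqrt k$, put $\z=\sqrt{k^2-kz}$. Then $|\z-k|\le|z|$ and $\z=k-z/2+O(1)$. By Proposition~\ref{semiclassical},
\[
\log G_{\l+kz}(x,y)=\tfrac{m-3}2\log k-kd+\tfrac12zd+O(d)\qquad(|z|<c_0\sqrt k).
\]
In particular $|G_{\l+kz}|\ge e^{-Ckd}\ge e^{-Cd^2/t}$. So \eqref{GK} gives the last part of \eqref{common}, and the same formula holds for $U(\l+kz)$. By Cauchy's estimates, $kt=kU'(\l)=d/2+O(d/\sqrt k)$, and $\Psi^{(j)}=O(dk^{-j/2})$ on $|z|\le1$ for $j\ge2$. This proves \eqref{common}.

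\emph{End of the proof in Cases 2 and 3.}
By \eqref{common} and Lemma~\ref{damping},
\begin{equation}\label{tail}
|G_{\l+ik\xi}|\le(1+c\xi^2)^{-ct}G_\l\qquad(\xi\in\mathbb R).
\end{equation}
For small $\xi$ it follows that
\[
-\tfrac12\Psi''(0)\xi^2+O(t\xi^4)=\Re\Psi(i\xi)\le C-ct\xi^2.
\]
Taking $\xi$ small but fixed, we find $\Psi''(0)\asymp t$. Thus $U''(\l)=\Psi''(0)/k^2\asymp t^3/n^2$. By \eqref{tail}, Fourier inversion is valid:
\[
e^{\l t}p(t,x,y)=\frac k{2\pi}\int_{\mathbb R}e^{-ik\xi t}G_{\l+ik\xi}\,d\xi=\frac{kK_\l}{2\pi}\Big(\int_{-\e'}^{\e'}e^{\Psi(i\xi)}d\xi+O(e^{-ct})\Big)
\]
for any small fixed $\e'$. Now \eqref{laplace} gives \eqref{eq:saddle}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gaussian}]
We have $\ell=-\vf'(0)$. By \eqref{relations}, $\s=\ell/2t+O(\s^2)$ and $\s\asymp n/t$. Hence
\[
t\s^2+\vf(\s)=\vf(0)-\frac{\ell^2}{4t}+O\Big(\frac{n^3}{t^2}\Big),\qquad\frac1{\sqrt{2\pi U''(\l)}}=\frac{\ell}{2\sqrt\pi\,t^{3/2}}\,e^{O(n/t)}.
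\]
The formula follows from \eqref{eq:saddle}.

If $d=o(\sqrt t)$, the ratio tends to $1$ by Theorem~\ref{expansion}. Conversely, consider a subsequence with $n\ge c\sqrt t$, and fix a small $\eta$. When $n\le\eta t$, the formula bounds the ratio by $e^{-cn^2/t}$ for large $t$. When $n\ge\eta t$, \eqref{crude} gives $e^{\l_0t}p\le CK_{\l_0}e^{ts^2-csn}$ for $0\le s\le1$. A small fixed $s$ then shows that the ratio is exponentially small.
\end{proof}

\section{Appendix I: Green function for large negative $\l$}

\begin{prop}\label{semiclassical}
In the negatively curved case, there are $c_0,k_0,C>0$ such that for $k\ge k_0$, $|\z-k|<c_0\sqrt k$ and $d(x,y)\ge1$,
\[
G_{-\z^2}(x,y)=\z^{(m-3)/2}e^{-\z d(x,y)+f(\z)},
\]
where $f$ is holomorphic in $\z$ and $|f|\le Cd(x,y)$.
\end{prop}

\begin{proof}
We use a complex version of the gradient estimate of Cheng and Yau \cite{CY}. Write $L=-\D$, $r=d(\cdot,y)$, $A=\operatorname{Hess}r$ and $H=Lr$. On $\{r\ge1\}$, comparison gives $a\le A\le C$ on $(\nabla r)^\perp$, for some $a\in(0,1]$. We also have $|\nabla H|\le C$ there. Indeed, differentiate the Riccati equation for $A$. Along each ray, the tangential part $T$ of $\nabla A$ satisfies
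\[
T_{ijl}'+\sum_q(A_{iq}T_{qjl}+A_{jq}T_{iql}+A_{lq}T_{ijq})=O(1),
\]
so it stays bounded. The other components of $\nabla A$ are bounded because $|\nabla r|=1$. Set $c_0=\sqrt a/4$.

\emph{Step 1. The unit sphere.}
The function $w=\z^{-(m-3)/2}e^{\z r}G_{-\z^2}(\cdot,y)$ solves $Lw-2\z\pp_rw=\z Hw$. There is no cut locus, so the short time expansion of the heat kernel and its derivatives \cite{BA} gives
\[
p(t,\cdot,y)=(4\pi t)^{-m/2}e^{-1/4t}(\Theta+O(t))\quad\text{in }C^2(\{r=1\}),\qquad t\le1,
\]
where $\Theta$ is smooth and positive. This is uniform in $y$ by cocompactness. Integrate against $e^{-\z^2t}$. The main term gives $\Theta$ times the Euclidean Green function at distance $1$, which is asymptotic to a positive multiple of $\z^{(m-3)/2}e^{-\z}$. The other contributions are smaller by a factor $O(1/k)$, since $\sqrt{\Re\z^2}=\Re\z+O(1)$.

Thus $w=e^{f_0}$ on $\{r=1\}$, with $f_0$ holomorphic in $\z$ and bounded in $C^2$. Extend $f_0$ to a function with bounded $C^2$ norm which vanishes for $r\ge2$. By integration along rays, it suffices to show that $w\ne0$ and $|\nabla w/w|\le C$ on $\{r\ge1\}$.

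\emph{Step 2. A continuity argument.}
For $R>3$ and $0\le\theta\le1$, consider on $\{1\le r\le R\}$ the problem
\[
Lw_\theta-2\z\pp_rw_\theta=\theta\z Hw_\theta,\qquad w_\theta|_{r=1}=e^{\theta f_0},\qquad\pp_rw_\theta|_{r=R}=0.
\]
For $g=e^{-\z r}w_\theta$, it is associated with the form
\[
\int\Big(|\nabla g|^2+\big(\z^2-(1-\theta)\z H\big)|g|^2\Big)+\z\int_{r=R}|g|^2,
\]
whose real part is at least $\|g\|_{H^1}^2$. So there is a unique smooth solution. It depends continuously on $\theta$ in $C^1$, and $w_0=1$. As $R\to\infty$, $e^{-\z r}w_1$ stays bounded in $H^1$ and converges to the unique $H^1$ solution of the exterior Dirichlet problem. Hence $w_1\to w$ locally in $C^1$.

Suppose that $w_\theta=e^f$ with $f=\theta f_0$ on $\{r=1\}$, and let $Y=\nabla f$. We claim that $|Y|\le c_0\sqrt k$ implies $|Y|\le C$, with $C$ independent of $k,\z,R,\theta$. For large $k$, the set of $\theta$ for which such an $f$ exists with $|Y|\le C$ is then open and closed. It contains $0$, hence also $1$, and the proposition follows on letting $R\to\infty$.

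\emph{Step 3. Proof of the claim.}
With the metric extended bilinearly,
\begin{equation}\label{HJ}
Lf-2\z\pp_rf+Y\cdot Y=\theta\z H.
\end{equation}
It follows that $|(L-2k\pp_r)(f-\theta f_0)|\le Ck$, while $(L-2k\pp_r)(r-1)\le-k$. Compare the real and imaginary parts of $f-\theta f_0$ with $\pm C(r-1)$ by the maximum principle. We get $|f-\theta f_0|\le C(r-1)$, so $|Y|\le C$ on $\{r=1\}$.

On $\{r=R\}$, $Y$ is tangent to the sphere. Differentiating $\pp_rf=0$ along the sphere gives $\pp_r|Y|^2=-2A(Y,\bar Y)$. So a positive maximum of $|Y|$ is not attained there.

It remains to consider an interior maximum of $|Y|$. The Bochner formula and \eqref{HJ} give
\[
\tfrac12L|Y|^2=|\nabla Y|^2+\operatorname{Ric}(Y,\bar Y)+\Re\big[(2\z\nabla_{\nabla r}Y+2\z AY-2\nabla_YY+\theta\z\nabla H)\cdot\bar Y\big].
\]
At the maximum, the left side is non-positive and $\Re(\nabla_{\nabla r}Y\cdot\bar Y)=0$. Let $Y^\perp$ be the part of $Y$ orthogonal to $\nabla r$. Since $|\Im\z|$ and $|Y|$ are at most $c_0\sqrt k$,
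\begin{align*}
0&\ge|\nabla Y|^2-4c_0\sqrt k\,|Y||\nabla Y|+ak|Y^\perp|^2-Ck|Y|\\
&\ge\tfrac12|\nabla Y|^2-\tfrac12ak|Y|^2+ak|Y^\perp|^2-Ck|Y|.
\end{align*}
By \eqref{HJ}, $|\pp_rf|\le C+C|\nabla Y|/k$. So $ak|\pp_rf|^2\le Ck+\frac12|\nabla Y|^2$ for large $k$. Combining these inequalities, $\frac12a|Y|^2\le C|Y|+C$, which proves the claim.
\end{proof}

\section{Appendix II: Random walks}

\begin{proof}[Proof of Theorem~\ref{walks}]
Let $X$ be a Cayley graph of $\G$, with one oriented edge of length $1$ from $g$ to $ga$ for every $g\in\G$ and every generator $a$. Let $o$ be the identity and $dz$ the counting measure on the vertices. The results of Section~\ref{sec:geometry} hold for $X$. For $x\in X$, let $\bar x$ be $x$ itself if it is a vertex, and the origin of its edge otherwise. Set $\l_0=1-1/R$, $J=[0,\l_0]$, and
\[
K_\l(x,y):=\sum_{n\ge0}r^{n+1}\mu^{*n}(\bar x^{-1}\bar y),\qquad r=\frac1{1-\l}.
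\]
This is the kernel of $(1-P-\l)^{-1}$, where $P$ is the Markov operator. Thus \eqref{riccati} is replaced by $\pp_\l K_\l=K_\l*K_\l$, and we drop the second term in the definition of $\VV$.

We check the other properties of $K_\l$ used in Corollary~\ref{lower} and in Sections~\ref{sec:4} and~\ref{sec:5}. Finiteness at $\l_0$, \eqref{harnack} and \eqref{easy} are in \cite[Section 2.1]{G}. Lemma~\ref{spheres} is \cite[Lemma 2.5]{G}. Parts (1) and (3) of Theorem~\ref{ancona} are \cite[Theorems 2.3 and 2.9]{G}. Since $\mu^{*2n}(g)$ and $\mu^{*(2n+1)}(g)$ are at most $\mu^{*2n}(o)$, dominated convergence shows that $K_{\l_0}\to0$ at infinity, and part (2) follows as before. Finally, $K_\l(o,o)$ is singular at $\l_0$ by Pringsheim's theorem.

Therefore Theorem~\ref{sqrt} holds for small $s_1$, which is the first assertion. Stieltjes inversion, as in Section~\ref{sec:6}, applies to the spectral measure of $P$ for the Dirac masses at $o$ and $g$. On an interval $[1/R-\e,1/R]$ independent of $g$, this measure has a density $\sqrt{1/R-E}\;h_g(E)$, with $h_g$ analytic and $h_g(1/R)>0$. This gives absolute continuity.

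If $\mu$ is aperiodic, then $r=R$ is the only singularity of the Green function on the circle $|r|=R$ \cite{Ca}. So $-1/R$ is not in the spectrum of $P$, and for some $\theta<1$,
\[
\mu^{*n}(g)=\int_{1/R-\e}^{1/R}E^n\sqrt{1/R-E}\;h_g(E)\,dE+O\big((\theta/R)^n\big).
\]
The substitution $E=e^{-v}/R$ and Watson's lemma give the expansion.
\end{proof}

\begin{thebibliography}{BHK}

\bibitem[Ag]{Ag} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.

\bibitem[A]{A} A. Ancona, Negatively curved manifolds, elliptic operators, and the Martin boundary, \emph{Ann. of Math.} 125 (1987).

\bibitem[AS]{AS} M. Anderson and R. Schoen, Positive harmonic functions on complete manifolds of negative curvature, \emph{Ann. of Math.} 121 (1985).

\bibitem[AJ]{AJ} J.-P. Anker and L. Ji, Heat kernel and Green function estimates on noncompact symmetric spaces, \emph{Geom. Funct. Anal.} 9 (1999).

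\bibitem[BA]{BA} G. Ben Arous, D\'eveloppement asymptotique du noyau de la chaleur hypoelliptique hors du cut-locus, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 21 (1988).

\bibitem[BHK]{BHK} M. Bonk, J. Heinonen and P. Koskela, \emph{Uniformizing Gromov hyperbolic spaces}, Ast\'erisque 270 (2001).

\bibitem[Bd]{Bd} C. Bordenave, Logarithmic regularity of spectral measures on infinite graphs, arXiv:2606.03006.

\bibitem[Bo]{Bo} P. Bougerol, Th\'eor\`eme central limite local sur certains groupes de Lie, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 14 (1981).

\bibitem[Br]{Br} R. Brooks, The bottom of the spectrum of a Riemannian covering, \emph{J. Reine Angew. Math.} 357 (1985).

\bibitem[Ca]{Ca} D. I. Cartwright, Singularities of the Green function of a random walk on a discrete group, \emph{Monatsh. Math.} 113 (1992).

\bibitem[CY]{CY} S. Y. Cheng and S.-T. Yau, Differential equations on Riemannian manifolds and their geometric applications, \emph{Comm. Pure Appl. Math.} 28 (1975).

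\bibitem[Ch]{Ch} G. Chevalier, Asymptotic expansion of passage probability for finite-range random walk on free groups, arXiv:2507.15392.

\bibitem[Da]{Da} H. E. Daniels, Saddlepoint approximations in statistics, \emph{Ann. Math. Statist.} 25 (1954).

\bibitem[DM]{DM} E. B. Davies and N. Mandouvalos, Heat kernel bounds on hyperbolic space and Kleinian groups, \emph{Proc. London Math. Soc.} 57 (1988).

\bibitem[G]{G} S. Gou\"ezel, Local limit theorem for symmetric random walks in Gromov-hyperbolic groups, \emph{J. Amer. Math. Soc.} 27 (2014).

\bibitem[GL]{GL} S. Gou\"ezel and S. Lalley, Random walks on co-compact Fuchsian groups, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46 (2013).

\bibitem[dH]{dH} P. de la Harpe, Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint, \emph{C. R. Acad. Sci. Paris} 307 (1988).

\bibitem[He]{He} H. Hennion, Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens, \emph{Proc. Amer. Math. Soc.} 118 (1993).

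\bibitem[H]{H} S. Hong, Local limit theorem of Brownian motion on metric trees, arXiv:2403.05089.

\bibitem[J]{J} P. Jolissaint, Rapidly decreasing functions in reduced $C^*$-algebras of groups, \emph{Trans. Amer. Math. Soc.} 317 (1990).

\bibitem[Ka]{Ka} T. Kato, \emph{Perturbation theory for linear operators}, Springer, 1966.

\bibitem[La1]{La1} S. Lalley, Finite range random walk on free groups and homogeneous trees, \emph{Ann. Probab.} 21 (1993).

\bibitem[La2]{La2} S. Lalley, Random walk on a surface group: boundary behavior of the Green's function at the spectral radius, arXiv:0710.5745.

\bibitem[LL]{LL} F. Ledrappier and S. Lim, Local limit theorem in negative curvature, \emph{Duke Math. J.} 170 (2021); arXiv:1503.04156.

\bibitem[LY]{LY} P. Li and S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, \emph{Acta Math.} 156 (1986).

\bibitem[N]{N} A. Nachmias, Regular hyperbolic tilings have no $\ell^2$ eigenfunctions, arXiv:2609.11857.

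\bibitem[Ni]{Ni} T. Nishida, A note on a theorem of Nirenberg, \emph{J. Differential Geom.} 12 (1977).

\bibitem[Nu]{Nu} R. Nussbaum, The radius of the essential spectrum, \emph{Duke Math. J.} 37 (1970).

\bibitem[Su]{Su} D. Sullivan, Related aspects of positivity in Riemannian geometry, \emph{J. Differential Geom.} 25 (1987).

\end{thebibliography}

\end{document}
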